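\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\def\R{\mathbb R}
\def\pa{\partial}
\def\ep{\varepsilon}
\def\vphi{\varphi}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\Err{\mathcal R}
\def\id{\mathrm{id}}
\def\Exp{\operatorname{Exp}}
\def\Pt{\widetilde P}
\def\rt{\widetilde\rho}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\nopagebreak\smallskip}

\title{Stability in the Lorentzian Calder\'on problem\\ in the presence of caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We bound the error made in recovering a time dependent Lorentzian metric from inexact measurements of solutions of its wave equation. Near every globally hyperbolic metric with non-compact Cauchy surfaces, measurements around a compact set determine the metric in that set, up to a diffeomorphism, with H\"older stability of any exponent less than one. The exponent one is not attainable. No curvature, convexity or no-caustics condition is placed on the reference metric. When measurements are made only along a timelike part of the boundary, we obtain H\"older stability in regions foliated by strictly null-convex hypersurfaces.

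The proof localizes the complementary solutions of Oksanen, Rakesh and Salo to a neighborhood of one light ray. A wave which jumps across a null hypersurface, added to its complementary wave, is a regular solution with a known trace on that hypersurface. Carleman estimates for these solutions recover a thin layer of the metric, and the measurements are then continued across the layer.
\end{abstract}

\section{Introduction}

Consider a medium which changes in space and in time, inside a region where no sources or receivers can be placed. Waves are generated and recorded outside the region, with some error, and we wish to bound the resulting error in the medium. This is the stability question for the Lorentzian Calder\'on problem. For time independent media, H\"older estimates are usually derived from ray transforms. That route is closed for time dependent media, because the light ray transform does not detect all singularities. A second difficulty is that wave fronts form caustics in media which are far from homogeneous.

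Let $(M,g_0)$ be a smooth connected globally hyperbolic Lorentzian manifold of dimension $1+n$, $n\ge2$. Fix a Cauchy temporal function $t$ (see \cite{BS}) and a compact domain $K\subset M$ with smooth boundary. A smooth Lorentzian metric $g$ is {\bf admissible} if $g=g_0$ outside $K$ and $dt$ is timelike for $g$. The level sets of $t$ are then Cauchy surfaces for $g$, so $\Box_g=\operatorname{div}_g\operatorname{grad}_g$ has retarded and advanced Green operators $G^+_g,G^-_g$, which are transposes of each other \cite{BGP}.

Sources and receivers are placed in a relatively compact open set $W\subset M\setminus K$. Fix an integer $\ell\ge0$, as large as desired, and measure the error in the data by
\[
\D_W(g,g'):=\sup\Big\{\Big|\int (G^+_{g'}F-G^+_gF)\,F'\,dV_{g_0}\Big| :\ F,F'\in C_c^\infty(W),\ \|F\|_{C^\ell},\|F'\|_{C^\ell}\le1\Big\}.
\]
This quantity does not change if $g'$ is replaced by $\psi^*g'$, for a diffeomorphism $\psi$ equal to the identity outside $K$. We study two problems.
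\begin{itemize}
\item (The full data problem.) Suppose $W$ surrounds $K$. Is there a $\psi$ for which $\psi^*g'-g$ is bounded by a power of $\D_W(g,g')$?
\item (The lateral data problem.) Suppose $W$ touches only a timelike part of $\pa K$, so that nothing is measured at initial or final times. In which part of $K$ does such a bound hold?
\end{itemize}

The usual boundary data control $\D_W$. If $u'=G^+_{g'}F$ and $v=G^-_gF'$, then Green's formula gives
\begin{equation}\label{green}
\begin{aligned}
\int (G^+_{g'}F-G^+_gF)F'\,dV_{g_0}
&=\int_K g'^{-1}(du',dv)\,dV_{g'}-\int_K g^{-1}(du',dv)\,dV_g\\
&=\int_{\pa K}(v\,\mathcal Nu'-u'\,\mathcal Nv),
\end{aligned}
\end{equation}
where $\mathcal Nu$ is the flux of the gradient of $u$. The last integral vanishes when $u'$ is replaced by a solution for $g$. So it is bounded by the distance of the Cauchy data of $u'$ from the Cauchy data set of $g$. On a timelike cylinder it is a matrix element of the difference of the Dirichlet-to-Neumann maps. The middle expression and the energy estimate show that
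\begin{equation}\label{lip}
\D_W(g,g')\le C\|g'-g\|_{C^0}\qquad\text{for $g,g'$ near $g_0$ in $C^1$.}
\end{equation}

For time independent metrics, Stefanov and Uhlmann \cite{SU05} proved H\"older stability near generic simple metrics. For time dependent metrics, Stefanov and Yang \cite{SY} proved stable determination of the jet at the boundary. In the interior, Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} proved uniqueness for a potential under curvature conditions on a known metric. Oksanen, Rakesh and Salo proved rigidity of the Minkowski metric \cite{ORS1}, and then uniqueness for two metrics, one of which is close to the Minkowski metric \cite{ORS2}. More generally, \cite{ORS2} allows one metric whose plane waves, from a suitable finite set of directions, have no caustics. See also \cite{CJLT} on the recovery of the principal part, and \cite{OS} for counterexamples on non-compact domains.

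The closest stability result is due to Filippas and Oksanen \cite{FO}, following \cite{KRS} in the flat case. It is a Lipschitz estimate for a potential. The metric is known, and the unknown region is assumed to be foliated by smooth light cones, which excludes caustics of those cones. We know of no earlier interior stability estimate for a general time dependent metric, even near Minkowski space.

{\em For the full data problem we obtain H\"older stability, with every exponent less than one, near every globally hyperbolic metric with non-compact Cauchy surfaces.} This is Theorem \ref{thm:full}.

{\em For the lateral data problem we obtain H\"older stability in regions foliated by strictly null-convex timelike hypersurfaces, with conjugate points allowed.} This is Theorem \ref{thm:lateral}.

The key idea comes from \cite{ORS3}, where a time independent principal part is recovered in the absence of caustics. There a plane wave which jumps across a characteristic surface is paired with a {\em complementary solution}, supported on the other side of the surface. Their sum is regular, so the Carleman estimate method of Bukhgeim and Klibanov \cite{BK} applies to it, and its trace on the surface satisfies a transport equation containing the unknown coefficients.

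We also borrow the spanning argument from \cite{ORS3}, the shift which aligns two wave fronts from Romanov \cite{R}, and the integration over a delay parameter from \cite{KRS}. Eikonal coordinates, the trace free normalization and the use of two rounds of estimates are from \cite{ORS2}. Layer stripping along convex leaves is modeled on \cite{UV,SUV}, and first arrival light rays were used in \cite{KLU} for nonlinear equations. The following points are specific to this article.
\begin{itemize}
\item We construct complementary solutions near a single achronal light ray, from inexact data. Such a ray has no conjugate points in its interior, and caustics elsewhere play no role.
\item Since the glued solutions are regular on both sides of the front, one local argument removes a layer bounded by either a spacelike or a null-convex timelike hypersurface.
\item The estimates are homogeneous in the size of $g'-g$. With full data this lets us raise the H\"older exponent to any number less than one. A related use of interpolation appears in \cite{SU09}.
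\end{itemize}

\section{Statements of the main results}

Norms are taken with respect to a fixed complete Riemannian metric on $M$, with exponential map $\Exp$. Causal notions refer to $g_0$ unless another metric is named, and causal curves are parametrized by $t$.

\begin{defn}
A smooth function $\rho$ is {\em pseudoconvex} on a set if, at each point of the set, $g_0^{-1}(d\rho,d\rho)\neq0$ and $\nabla^2\rho(v,v)>0$ for all null vectors $v\neq0$ with $d\rho(v)=0$.
\end{defn}

The second condition is vacuous where $d\rho$ is timelike. Where $d\rho$ is spacelike, it says that the level set is strictly null-convex.

\begin{theorem}[Stability for the full data problem]\label{thm:full}
Suppose some inextendible causal curve does not meet $K$. Let $\Omega\supset K$ be open and relatively compact, and let $W=\Omega\setminus K$. For every $\mu\in(0,1)$ and $m\ge0$ there are $k$ and $\ep_0>0$ with the following property. If $g,g'$ are admissible and
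\begin{equation}\label{close}
\|g-g_0\|_{C^k}+\|g'-g_0\|_{C^k}\le\ep_0,\qquad \D_W(g,g')\le\ep,\qquad 0<\ep\le\ep_0,
\end{equation}
then there is a diffeomorphism $\psi$ of $M$, equal to the identity outside $K$, such that
\[
\|\psi^*g'-g\|_{C^m(K)}\le\ep^\mu .
\]
\end{theorem}

\begin{theorem}[Stability for the lateral data problem]\label{thm:lateral}
Suppose $\rho\in C^\infty(M)$ is pseudoconvex, with $d\rho$ spacelike, on $K\cap\{\rho\ge0\}$. Let $\Omega$ be a relatively compact open neighborhood of this set, and let $W=\Omega\setminus K$. For every $c>0$ and $m\ge0$ there are $\mu>0$, $k$ and $\ep_0>0$ with the following property. If admissible $g,g'$ satisfy \eqref{close}, then there is a diffeomorphism $\psi$ of $M$, equal to the identity outside $K$, such that
\[
\|\psi^*g'-g\|_{C^m(K\cap\{\rho\ge c\})}\le\ep^\mu .
\]
\end{theorem}

\noindent Remarks:
\begin{itemize}
\item If the Cauchy surfaces are not compact, some integral curve of $\nabla t$ misses $K$. So Theorem \ref{thm:full} holds near every globally hyperbolic metric on $\R^{1+n}$ which is Minkowski outside a compact set.

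\item Theorem \ref{thm:full} fails for $\mu=1$, even with a constant on the right. Let $g=g_0$ be the Minkowski metric and $g'=e^{2f}g_0$, where $f=\lambda^{-k-1}\chi\cos(\lambda x^1)$ and $\chi\neq0$ is supported in $K$. By \eqref{lip}, $\D_W\le C\lambda^{-k-1}$. The scalar curvature of $g'$ has supremum comparable to $\lambda^{-k+1}$, so $\|\psi^*g'-g_0\|_{C^2}\ge \lambda^{-k+1}/C$ for every $\psi$.

\item Suppose $\pa K$ is timelike and strictly null-convex at $p$, and $K=\{\rho_1\le0\}$ near $p$. Take $\rho=\rho_1+\kappa(r^2-|x|^2)$ in coordinates centered at $p$, with $\kappa,r$ small, and make $\rho$ negative on the rest of $K$. Theorem \ref{thm:lateral} shows that measurements in any neighborhood of $p$ determine the metric near $p$ with H\"older stability.

\item In Theorem \ref{thm:lateral} the metrics may differ for all times, since a cutoff beyond the time range of $W$ does not affect the data. For example, let $g_0=-dt^2+g_1(x)$ and let $\kappa>0$ be strictly $g_1$-convex, without critical points, on a compact spatial domain. For small $\beta>0$ the function $\rho=\kappa(x)-\beta t^2$ meets the hypothesis over that domain. This is the convexity assumption of \cite{ORS3}, without the no-caustics assumption made there.

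\item Unlike \cite{ORS2,ORS3,FO}, we use all sources in $W$, and we require both metrics to be near $g_0$. The constants are not explicit.
\end{itemize}

Both theorems are proved by contradiction, so we work with sequences. Fix $\mu\in[0,1)$, positive numbers $\ep_j\to0$, and admissible metrics $g_j,g_j'$ converging to $g_0$ in $C^\infty$. We omit the index $j$, and all statements are meant for large $j$. Constants do not depend on $j$.

\begin{defn}
A sequence of non-negative numbers is {\em tame} if it tends to zero and is $O(\ep_j^{\mu-\delta})$ for every $\delta>0$. It is {\em small} if it is $O(\ep_j^{\mu+\delta})$ for some $\delta>0$.
\end{defn}

A sequence of tensor fields is tame or small in a norm if the sequence of norms is. If no norm is named, we mean every $C^m$ norm. On an open set, we mean on each compact subset. For a family depending on a parameter we take the supremum over the parameter. If $\Psi=\Exp\xi$ is a map near the identity, $\Psi-\id$ stands for the vector field $\xi$, and $\Psi$ is called tame if $\xi$ is. A sequence of distributions $u$ is {\em weakly small} in an open set if, for each compact subset $L$, there is an $l$ such that
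\[
\sup\{|\langle u,f\rangle| :\ \operatorname{supp}f\subset L,\ \|f\|_{C^l}\le1\}
\]
is small. We use three elementary facts.
\begin{itemize}
\item[(F1)] On a ball or half ball, if $u$ is tame in $C^{m+1}$ and weakly small, then $u$ is small in $C^m$. To see this, test $u$ against bumps of width $\ep^b$, with $b>0$ small, to get smallness in $C^0$, and then interpolate. Interpolation also shows that a tame sequence which is $O(\ep^{\mu+\delta})$ in $C^0$ is $O(\ep^{\mu+\delta/2})$ in every $C^m$.
\item[(F2)] A sequence bounded by $e^{C\sigma}\cdot\text{small}+e^{-\sigma/C}\cdot\text{tame}$, for all $\sigma\ge\sigma_0$, is small. Take $\sigma=b\log(1/\ep)$ with $b>0$ small.
\item[(F3)] Solutions of ordinary differential equations, and of the Cauchy problem for the wave equation, are Lipschitz functions of the coefficients and the data, with a finite loss of derivatives. So tame changes have tame effects.
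\end{itemize}

The no-caustics condition of \cite{ORS3} is replaced by a condition on a single ray.

\begin{defn}\label{def:clear}
A null geodesic segment $\gamma:[t_-,t_+]\to M$ is a {\em clear ray} if
\begin{itemize}
\item[(i)] $J^+(\gamma(t_-))\cap J^-(\gamma(t_+))=\gamma$;
\item[(ii)] near $\gamma$ there is a smooth $\hat\alpha$ with $g_0^{-1}(d\hat\alpha,d\hat\alpha)=0$, whose gradient is non-zero and tangent to $\gamma$.
\end{itemize}
\end{defn}

\begin{prop}[Clear rays]\label{prop:ray}
\begin{itemize}
\item[(a)] If $\gamma$ satisfies (i) and $\T$ is a neighborhood of $\gamma$, there is a neighborhood $\T'$ of $\gamma$ such that every causal curve of $g_0$, $g$ or $g'$ with endpoints in $\T'$ stays in $\T$.
\item[(b)] If a null geodesic is achronal on $[t',t_0]$ and $t'<t_-<t_0$, then its restriction to $[t_-,t_+]$ is a clear ray for all $t_+>t_0$ close enough to $t_0$.
\end{itemize}
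\end{prop}

Given $\rho\in C^\infty(M)$, put $K_+=K\cap\{\rho\ge0\}$. Let $\Omega$ be a relatively compact open neighborhood of $K_+$, and define
\[
W:=\Omega\setminus K,\qquad X_c:=K\cap\{\rho\le c\},\qquad Z_c:=\Omega\setminus X_c .
\]
At level $c$ of the layer stripping, $X_c$ is the unknown region and $Z_c$ is the known region. The next four propositions assume the following.
\begin{itemize}
\item[(H1)] $\rho$ is pseudoconvex on $K_+$, and each $p\in K_+$ lies on a clear ray with both endpoints in $Z_{\rho(p)}$.
\item[(H2)] $g'-g$ is tame and $\D_W(g,g')$ is small.
\end{itemize}
The neighborhoods and the numbers $\eta_0,\eta_p$ in these propositions depend only on $g_0,K,\rho,\Omega,p$, and not on the sequences.

\begin{prop}[Continuation of the data]\label{prop:cont}
Suppose $c\ge0$ and $g'=g$ outside $X_c$. For every compact $L\subset Z_c$ there is an $l$ such that $(G^\pm_{g'}-G^\pm_g)f$ is small in $C^1(L)$, uniformly for $f$ supported in $L$ with $\|f\|_{C^l}\le1$.
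\end{prop}

For a solution $\alpha$ of the eikonal equation $g^{-1}(d\alpha,d\alpha)=0$, define the transport operator
\[
Ta:=2g^{-1}(d\alpha,da)+(\Box_g\alpha)\,a .
\]
The operator $T'$ is defined in the same way from $g'$ and $\alpha'$.

\begin{prop}[The complementary solutions]\label{prop:comp}
Let $p\in K_+$ and $c=\rho(p)$. There are a neighborhood $O\subset\Omega$ of $p$, a number $\eta_0>0$, and finitely many functions $\hat\alpha_\nu:O\to(-\frac12,\frac12)$, $\nu=0,1,\dots$, with the following properties.
\begin{itemize}
\item[(a)] The $d\hat\alpha_\nu$ are null, and $d\hat\alpha_0,\dots,d\hat\alpha_n$ form a basis at $p$. A quadratic form on $T_p^*M$ which vanishes on all the $d\hat\alpha_\nu(p)$ is a multiple of $g_0^{-1}$.
\item[(b)] Suppose $0<\eta\le\eta_0$ and $g'=g$ outside $X_{c+\eta}$. For each $\nu$ there are solutions $\alpha,\alpha'$ of the eikonal equations of $g,g'$ which converge to $\hat\alpha_\nu$, and solutions of $Ta=0$, $T'a'=0$ which converge to a positive function, all in $C^\infty(O)$. For $|s|\le1$ there are $w_s,w_s'$, bounded in $C^4(O)$, with
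\[
\Box_gw_s=0,\quad w_s=a\ \text{ on }\{\alpha=s\},\qquad
\Box_{g'}w'_s=0,\quad w'_s=a'\ \text{ on }\{\alpha'=s\}.
\]
\item[(c)] The differences $\alpha'-\alpha$ and $a'-a$ are tame in $O$ and small in $O\cap Z_{c+\eta}$. The same holds for $w_s'-w_s$ in $C^3$.
\end{itemize}
\end{prop}

\begin{prop}[Recovery near a point]\label{prop:local}
Let $p\in K_+$ and $c=\rho(p)$. There are a neighborhood $O_p$ of $p$ and $\eta_p>0$ with the following property. If $0<\eta\le\eta_p$ and $g'=g$ outside $X_{c+\eta}$, then there is a tame map $\Psi:O_p\to M$ such that $\Psi^*g'-g$ is small in $O_p$, $\Psi=\id$ on $O_p\setminus K$, and $\Psi-\id$ is small in $O_p\cap\{\rho>c+\eta\}$.
\end{prop}

\begin{prop}[Layer stripping]\label{prop:layer}
For every $c>0$ there is a tame diffeomorphism $\psi$ of $M$, equal to the identity outside $K$, such that $\psi^*g'-g$ is small on $K\cap\{\rho\ge c\}$.
\end{prop}

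The proofs rely on the following estimates. The first is H\"ormander's Carleman estimate \cite[Chapter 28]{H}. The second is a local form of the estimate on a characteristic surface used in \cite{ORS3}.

\begin{prop}\label{prop:carl}
Let $\rt$ be pseudoconvex on a compact set $L$, and let $\vphi=e^{\lambda\rt}$ with $\lambda$ large and fixed. For large $\sigma$ and all $z\in C^2(M)$ supported in $L$,
\begin{equation}\label{carl}
\sigma^{1/2}\,\big\|e^{\sigma\vphi}(|dz|+\sigma|z|)\big\|_{L^2}\le C\|e^{\sigma\vphi}\Box_gz\|_{L^2}.
\end{equation}
If $\alpha$ solves the eikonal equation of $g$ near $L$ and $d\alpha\neq0$, then for every $s$
\begin{equation}\label{trace}
\|e^{\sigma\vphi}Tz\|_{L^2(\{\alpha=s\})}\le C\|e^{\sigma\vphi}\Box_gz\|_{L^2}.
\end{equation}
The constants are uniform for $g$ near $g_0$, when $g,\rt,\alpha$ vary in $C^\infty$-compact families with these properties.
\end{prop}

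The rest of the article is arranged as follows.
\begin{itemize}
\item Section \ref{sec:comp} constructs the complementary solutions and proves Proposition \ref{prop:comp}.
\item Sections \ref{sec:local} and \ref{sec:layer} prove Propositions \ref{prop:local} and \ref{prop:layer}.
\item Sections \ref{sec:full} and \ref{sec:lateral} prove the two theorems.
\item The appendix proves Propositions \ref{prop:ray}, \ref{prop:carl} and \ref{prop:cont}, and a lemma on almost isometries.
\end{itemize}

\section{The construction of the complementary solutions}\label{sec:comp}

We prove Proposition \ref{prop:comp}. Write $P,P',G^\pm,G'^\pm$ for the wave and Green operators of $g,g'$, and put $Z=Z_{c+\eta}$.

\step{The phases}
Let $\gamma$ be a clear ray through $p$ with endpoints in $Z_c$. Choose the sign of $\hat\alpha$ in Definition \ref{def:clear} so that it is non-decreasing along future directed causal curves. We work in the slab $t_-\le t\le t_+$, and call a neighborhood of a ray in this slab a tube.

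The function $\hat\alpha$ is obtained from its values on $\{t=t_-\}$ by the method of characteristics, and the characteristics foliate a tube. This remains true, on a fixed tube $\T$, after small changes of the metric and of the initial values. After shrinking $\T$, choose $\tau,\eta_0>0$ so that the two ends $\overline\T\cap\{|t-t_\pm|\le\tau\}$ lie in $Z_{c+\eta_0}$. Let $\T'\subset\T$ be a tube given by Proposition \ref{prop:ray}(a).

Every null covector at $p$ near $d\hat\alpha(p)$ is the differential of one of the perturbed solutions for $g_0$. Indeed, follow its bicharacteristic back to $\{t=t_-\}$, and add a suitable small affine function of local coordinates to the initial values. An open piece of the null cone spans $T_p^*M$. Since $n\ge2$, a quadratic form vanishing on such a piece is a multiple of $g_0^{-1}$. So we can pick finitely many solutions $\hat\alpha_\nu$ which satisfy (a) and whose characteristics through $p$ lie in $\T'$. We scale them so that $|\hat\alpha_\nu|<\frac12$ on $\T$.

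Fix $\nu$. Let $\alpha,\alpha'$ solve the eikonal equations of $g,g'$ on $\T$, with the same initial values as $\hat\alpha_\nu$. By (F3), $\beta:=\alpha'-\alpha$ is tame. Choose tubes $\T_1\Subset\T_2\Subset\T'$, made of characteristics of $\hat\alpha_\nu$ and containing the one through $p$. Put
\[
Y:=Z\cap\T_1\cap\{t_-+\tau<t<t_+\}.
\]

\step{The incoming waves}
Choose a smooth function $a^{\rm in}$ compactly supported in $\T_2\cap\{t=t_-\}$. Define $a_0,a_1,\dots$ by
\[
Ta_0=0,\quad Ta_i=-Pa_{i-1},\qquad a_0=a^{\rm in},\quad a_i=0\ \text{ on }\{t=t_-\},\qquad i\ge1.
\]
These functions are supported in $\T_2$. For a large integer $J$ and $|s|\le1$, put
\[
A_s:=\sum_{i=0}^Ja_i\frac{(\alpha-s)^i}{i!},\qquad \U_s:=A_sH(\alpha-s),\qquad \V_s:=A_sH(s-\alpha),
\]
where $H$ is the Heaviside function. The eikonal and transport equations give
\begin{equation}\label{prog}
P\U_s=(Pa_J)\frac{(\alpha-s)^J}{J!}H(\alpha-s),\qquad
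P\V_s=(Pa_J)\frac{(\alpha-s)^J}{J!}H(s-\alpha).
\end{equation}
Primed objects are defined from $g',\alpha'$ and the same $a^{\rm in}$. The differences $a_i'-a_i$ are tame.

Let $\chi_-(t)$ vanish near $t_-$ and equal $1$ for $t\ge t_-+\tau$. On the first end of $\T_2$ we have $g'=g$, hence $\alpha'=\alpha$ and $a_i'=a_i$. So the source $F_s^-:=[P,\chi_-]\U_s$ is the same for the two metrics. Define
\[
U_s:=G^+F_s^-,\qquad U_s':=G'^+F_s^- .
\]
In the slab we have $U_s=\chi_-\U_s+R_s^+$, where $PR_s^+=-\chi_-P\U_s$ and $R_s^+$ vanishes near $t=t_-$. By \eqref{prog} and the energy estimates, $R_s^+$ is bounded in $H^{J+1}$. The same holds for $R_s'^+$, and $R_s'^+-R_s^+$ is tame in $H^J$. Given $q$, we can therefore choose $J$ so that the remainders are bounded in $C^{q+1}$ and their difference is tame in $C^{q+1}$.

A causal curve from the support of $F_s^-$ to a point of $\T'$ stays in $\T$, and $\alpha$ does not decrease along it. Hence $U_s$ and $R_s^+$ vanish on $\T'\cap\{\alpha<s\}$. The same argument applies to $g'$. So, on $\T'\cap\{t\ge t_-+\tau\}$,
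\begin{equation}\label{jump}
U_s=u_sH(\alpha-s),\quad U_s'=u_s'H(\alpha'-s),\qquad u_s:=A_s+R_s^+,\quad u_s':=A_s'+R_s'^+ .
\end{equation}
For a test function $f$ supported in $Z$ we have
\[
\langle U_s'-U_s,f\rangle=\langle F_s^-,(G'^--G^-)f\rangle .
\]
The source $F_s^-$ is a first order operator applied to a bounded function, and it is supported in a compact subset of $Z$. So Proposition \ref{prop:cont} shows that $U_s'-U_s$ is weakly small in $Z$.

\step{The phases agree in the known region}
We claim that $\beta$ is small in $Y$. Choose $a^{\rm in}$ positive on the initial face of $\overline{\T_1}$. Let $x$ lie in a compact subset of $Y$, and put $s=\alpha(x)$ and $B=|\beta(x)|$. Let $\Theta$ be a tame bound for $|d\beta|$ and $|u_s'-u_s|$. In a coordinate chart, take a bump function $f\ge0$ equal to $1$ on the ball of radius $r$ about $x$ and supported in the ball of radius $2r$. By \eqref{jump},
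\[
U_s'-U_s=u_s\big(H(\alpha'-s)-H(\alpha-s)\big)+(u_s'-u_s)H(\alpha'-s).
\]
Since $u_s(x)=a_0(x)$, we have $u_s\ge1/C$ on the support of $f$ when $r$ is small.

Suppose $B\ge Cr\Theta$ with $C$ large. Then $\beta$ has one sign, and $|\beta|\ge B/2$, on the support of $f$. The integral of $f$ against the first term has absolute value at least $r^n\min(B,r)/C$. The integral against the second is $O(r^{n+1}\Theta)$. So, whether or not $B\ge Cr\Theta$,
\[
\min(B,r)\le Cr\Theta+\text{small}\cdot r^{-l-n}
\]
for some $l$. Take $r=\ep^b$, with $b>0$ so small that $\text{small}\cdot r^{-l-n-1}$ is still small. The right side is then small. It is also $o(r)$, because $\Theta\to0$. Hence the minimum equals $B$, and $B$ is small, uniformly in $x$. The claim follows from (F1).

\step{The amplitudes agree in the known region}
From now on $a^{\rm in}$ is supported in the initial face of $\T_1$, and is positive on the characteristic through $p$. We claim that every $a_i'-a_i$ is small in $Y$.

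The function $H(\alpha'-s)-H(\alpha-s)$ is small in $L^1$ on compact subsets of $Y$. So $(u_s'-u_s)H(\alpha-s)$ is weakly small in $Y$. Let $x\in Y$ and $s=\alpha(x)$. By (F1) on a half ball, the $q$-jet of $u_s'-u_s$ at $x$ is small, locally uniformly in $x$.

The remainders $R_s^+$ and $R_s'^+$ are bounded in $C^{q+1}$ and vanish for $\alpha\le s$ and $\alpha'\le s$, respectively. As $\beta$ is small, their $q$-jets at $x$ are small. Therefore the $q$-jet at $x$ of
\[
\sum_{i=0}^J(a_i'-a_i)\frac{(\alpha-s)^i}{i!}
\]
is small. Its $i$-th derivative in a direction transversal to $\{\alpha=s\}$ is a non-zero multiple of $a_i'-a_i$, plus derivatives of the earlier differences. Induction on $i$, with (F1), proves the claim for $i\le q$. The $a_i$ do not depend on $J$, so $q$ is arbitrary.

\step{The complementary waves}
Fix $J$ corresponding to $q=3$. Let $\chi_+(t)$ vanish near $t_+$ and equal $1$ for $t\le t_+-\tau$. Define
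\[
F_s^+:=[P,\chi_+]\V_s,\quad F_s'^+:=[P',\chi_+]\V_s',\qquad V_s:=G^-F_s^+,\quad V_s':=G'^-F_s'^+ .
\]
The two sources are supported in a compact subset of $Y$, on which $P'=P$. By the two claims, $\V_s'-\V_s$ is small in $L^1$ there. In the identity
\[
V_s'-V_s=(G'^--G^-)F_s^++G'^-(F_s'^+-F_s^+),
\]
the first term is weakly small in $Z$ by Proposition \ref{prop:cont}, as before. The second is weakly small because $G'^+$ maps test functions bounded in $C^l$, $l$ large, to functions bounded in $C^1$.

Reversing time in the argument for $U_s$, we get $V_s=\chi_+\V_s+R_s^-$, where $R_s^-$ is bounded in $C^4$ and vanishes on $\T'\cap\{\alpha\ge s\}$. The same holds for $V_s'$, and $R_s'^--R_s^-$ is tame in $C^4$.

Let $O\subset\Omega$ be a neighborhood of $p$, compactly contained in $\T_1\cap\{t_-+\tau<t<t_+-\tau\}$, on which the limit of $a_0$ has a positive lower bound. We choose one $O$ for all $\nu$. On $O$ the jumps of $U_s$ and $V_s$ cancel, and
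\[
w_s:=U_s+V_s=A_s+R_s^++R_s^-,\qquad w_s':=U_s'+V_s'=A_s'+R_s'^++R_s'^- .
\]
No source meets $O$, so these functions solve the wave equations there. Both remainders vanish on the front, which gives (b) with $a=a_0$ and $a'=a_0'$. Finally, $w_s'-w_s$ is tame in $C^4$ and weakly small in $O\cap Z$, so (c) follows from (F1). \qed

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}

We use the objects of Proposition \ref{prop:comp}, with a subscript $\nu$ when the direction matters. We say that a function is {\em controlled} if it is tame near $p$ and small in the part of that neighborhood lying in $Z_{c+\eta}$.

\step{Fixing the gauge}
Both $(\alpha_0,\dots,\alpha_n)$ and $(\alpha_0',\dots,\alpha_n')$ are coordinates on a fixed neighborhood of $p$. Define $\Psi$ by
\[
\alpha_\nu'\circ\Psi=\alpha_\nu,\qquad \nu=0,\dots,n.
\]
Then $\Psi-\id$ is controlled. Replace $g'$ and all $\alpha_\nu',a_\nu',w_{\nu,s}'$ by their pullbacks under $\Psi$. The equations in Proposition \ref{prop:comp}(b) still hold. The differences $g'-g$ and $\beta_\nu:=\alpha'_\nu-\alpha_\nu$ are controlled, and $w_{\nu,s}'-w_{\nu,s}$ is controlled in $C^2$. Moreover $\beta_\nu=0$ for $\nu\le n$. We must show that the new $g'-g$ is small near $p$.

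Define
\[
\omega:=\frac{n+1}{g_{ik}g'^{ik}},\qquad h:=\omega g'^{-1}-g^{-1},\qquad P:=\Box_g,\qquad \Pt:=\omega\Box_{g'} .
\]
The tensor $h$ is trace free with respect to $g$. In the coordinates $\alpha_0,\dots,\alpha_n$,
\begin{equation}\label{diff}
\Pt-P=h^{ik}\pa_i\pa_k+b^i\pa_i,\qquad b^i:=(\Pt-P)\alpha_i ,
\end{equation}
and $\omega-1$, $h$, $b$ are controlled. The two eikonal equations give $|h(d\alpha_\nu,d\alpha_\nu)|\le C|d\beta_\nu|$. By Proposition \ref{prop:comp}(a) and continuity, on a fixed neighborhood of $p$ we have
\begin{equation}\label{span}
|h|\le C\sum_\nu|d\beta_\nu| .
\end{equation}

\step{Aligning the fronts}
Fix $\nu$ and omit it. Take coordinates $y^0,\dots,y^n$ with $y^0=\alpha$, and define
\[
\Phi(y):=(y^0+\beta(y),y^1,\dots,y^n),\qquad z_s:=w_s'-w_s\circ\Phi,\qquad e:=a'-a\circ\Phi .
\]
Since $\alpha\circ\Phi=\alpha'$, we have $z_s=e$ on $\{\alpha'=s\}$. Also $z_s$ is controlled in $C^2$. Put $E:=|h|+|\beta|+|d\beta|$ and
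\begin{align*}
A^{ik}&:=\omega g'^{-1}(d\Phi^i,d\Phi^k)-g^{ik}\circ\Phi=O(E),\\
B^i&:=\Pt\Phi^i-(Py^i)\circ\Phi=(\Pt-P)y^i+\delta^i_0\,\Pt\beta+O(|\beta|).
\end{align*}
Use the chain rule, and subtract the identities $(Pw_s)\circ\Phi=0$ and $(Ta)\circ\Phi=0$. This gives
\begin{align*}
-\Pt z_s&=A^{ik}\,(\pa_i\pa_kw_s)\circ\Phi+B^i\,(\pa_iw_s)\circ\Phi,\\
-\omega T'e&=2A^{0k}\,(\pa_ka)\circ\Phi+B^0\,a\circ\Phi .
\end{align*}
The first identity holds on both sides of the front, with $w_s$ bounded in $C^2$. This is where the complementary solution is needed. Since $a$ has a positive lower bound, we obtain
\begin{align}
|\Pt z_s|&\le C\big(E+|b|+|\Pt\beta|\big),\label{upper}\\
|(\Pt-P)\alpha+\Pt\beta|&\le C\big(|T'e|+E\big).\label{lower}
\end{align}

\step{The weights}
In fixed coordinates $x$ centered at $p$, put
\[
\rt:=\rho-c-\kappa|x|^2,\qquad \rt_s:=\rt-\kappa(\alpha'-s)^2,\qquad |s|\le1 .
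\]
Pseudoconvexity is an open condition in $C^2$. Choose $\kappa,r>0$ so small that all these functions, for all $\nu$, are uniformly pseudoconvex on $D:=\{|x|\le2r\}$, and so that the preceding constructions are valid near $D$. Let $\vphi=e^{\lambda\rt}$ and $\vphi_s=e^{\lambda\rt_s}$, with $\lambda$ as in Proposition \ref{prop:carl}. Then $\vphi_s=\vphi$ on $\{\alpha'=s\}$ and $\vphi_s\le\vphi-(\alpha'-s)^2/C$ on $D$. Hence
\begin{equation}\label{gain}
\int_{-1}^1e^{2\sigma\vphi_s}\,ds\le C\sigma^{-1/2}e^{2\sigma\vphi}\qquad\text{on }D .
\end{equation}

Put $D':=\{|x|<r\}$ and $r_0:=\kappa r^2/4$, and require $\eta\le r_0$. Write
\[
\|f\|_\sigma:=\|e^{\sigma\vphi}f\|_{L^2(D')},
\]
and let $\Err$ stand for any quantity of the form
\[
e^{C\sigma}\cdot\text{small}+e^{\sigma\vphi_*}\cdot\text{tame},\qquad \vphi_*:=e^{-2\lambda r_0}.
\]
At each point of $D\setminus D'$, either $\rt\le-2r_0$ or $\rho\ge c+2r_0$. So, if $f$ is controlled in $C^0$,
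\begin{equation}\label{edge}
\|e^{\sigma\vphi}f\|_{L^2(D\setminus D')}\le\Err .
\end{equation}
Fix a cutoff $\chi$ supported in $D$ and equal to $1$ on $D'$.

\step{The estimates}
Apply \eqref{trace}, for $g'$ and the weight $\vphi_s$, to $\chi z_s$. The operator $T'$ is tangent to $\{\alpha'=s\}$, so $T'z_s=T'e$ there. Square the estimate and integrate over $s\in[-1,1]$. On the left, these hypersurfaces foliate $D'$. On the right, use \eqref{upper}, \eqref{gain} and \eqref{edge}. The result is
\[
\|T'e\|_\sigma\le C\sigma^{-1/4}\big(\|E\|_\sigma+\|b\|_\sigma+\|\Pt\beta\|_\sigma\big)+\Err .
\]
With \eqref{lower}, and restoring the index $\nu$, this gives
\begin{equation}\label{main}
\|(\Pt-P)\alpha_\nu+\Pt\beta_\nu\|_\sigma\le C\|E_\nu\|_\sigma+C\sigma^{-1/4}\big(\|b\|_\sigma+\|\Pt\beta_\nu\|_\sigma\big)+\Err .
\end{equation}

For $\nu\le n$ we have $\beta_\nu=0$, and the left side is $\|b^\nu\|_\sigma$. Summing over these $\nu$ and taking $\sigma$ large, we get
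\begin{equation}\label{best}
\|b\|_\sigma\le C\|h\|_\sigma+\Err .
\end{equation}
For any $\nu$, \eqref{diff} gives $|(\Pt-P)\alpha_\nu|\le C(|h|+|b|)$. So \eqref{main} and \eqref{best} imply
\[
\|\Pt\beta_\nu\|_\sigma\le C\|E_\nu\|_\sigma+\Err .
\]
Now apply \eqref{carl}, for $g'$ and the weight $\vphi$, to $\chi\beta_\nu$. Sum over $\nu$ and use \eqref{span} and \eqref{edge}, to obtain
\[
\sigma^{1/2}\sum_\nu\big\||\beta_\nu|+|d\beta_\nu|\big\|_\sigma\le C\sum_\nu\big\||\beta_\nu|+|d\beta_\nu|\big\|_\sigma+\Err .
\]
For large $\sigma$ the sum on the right is absorbed. By \eqref{span} and \eqref{best},
\[
\|h\|_\sigma+\|b\|_\sigma\le\Err .
\]
On the neighborhood $O':=D'\cap\{\rt>-r_0\}$ of $p$ we have $\vphi\ge e^{-\lambda r_0}>\vphi_*$. By (F2), $h$ and $b$ are small in $L^2(O')$, and by (F1) they are small in $O'$.

\step{The conformal factor and the boundary of $K$}
The metric $\hat g:=\omega^{-1}g'$ has inverse $g^{-1}+h$, so $\hat g-g$ is small in $O'$. Since
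\[
\Pt f=\Box_{\hat g}f+\frac{n-1}2\,\hat g^{-1}(d\log\omega,df),
\]
and $\Pt-P$ has small coefficients, $d\log\omega$ is small in $O'$. Here we used $n\ge2$.

Take a coordinate ball about $p$, compactly contained in $O'$, which either misses $\pa K$ or meets $K$ in a half ball. Choose $\eta_p\le\min(\eta_0,r_0)$ so that the ball contains a point with $\rho>c+\eta_p$. Near that point $\omega-1$ is small. Hence $\omega-1$ and $g'-g$ are small on the ball. In the original notation, $\Psi^*g'-g$ is small there.

It remains to arrange that $\Psi=\id$ outside $K$. On the closed half ball outside $K$, if there is one, the identity is an isometry from $g$ to $g'$. Also $\Psi-\id$ is small near an interior point of this half ball. By Lemma \ref{lem:iso}, $\Psi-\id$ is small on all of it. Subtract from $\Psi-\id$ a small smooth extension of its restriction to the half ball, and let $O_p$ be a smaller concentric ball. The new $\Psi$ has all the required properties. \qed

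\section{Proof of Proposition \ref{prop:layer}}\label{sec:layer}

The assertion holds, with $\psi=\id$, when $c>\max_K\rho$. If it holds for one value of $c$, it holds for all larger values. Let $c$ be the infimum of the positive values for which it holds, and suppose $c>0$. We will show that it holds for a smaller value.

Put $\Sigma:=K\cap\{\rho=c\}$. The flow of a vector field $N$ with $N\rho=1$ gives product coordinates near $\Sigma$, with $\rho$ as the last coordinate. By compactness there are finitely many points $p_i\in\Sigma$, open subsets $B_i$ of $\{\rho=c\}$ covering $\Sigma$, and $d\in(0,c)$ such that
\[
\overline{B_i}\times[c-d,c+d]\subset O_{p_i}.
\]
Choose $f_i\in C_c^\infty(B_i)$ whose sum is $1$ on a neighborhood $B$ of $\Sigma$ in $\{\rho=c\}$. Decrease $d$ so that
\[
K\cap\{|\rho-c|\le d\}\subset B\times[c-d,c+d].
\]
If $\Sigma$ is empty, this just means that the left side is empty. Fix $\eta>0$ smaller than $d/4$ and all the $\eta_{p_i}$.

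The assertion at level $c+\eta/2$ provides a diffeomorphism $\psi_1$. Let $\chi_1(\rho)$ equal $1$ for $\rho\le c+\eta/2$ and $0$ for $\rho\ge c+\eta$, and put
\[
g'':=g+\chi_1(\rho)\,(\psi_1^*g'-g).
\]
Then $g''$ is admissible, $g''=g$ outside $X_{c+\eta}$, and $g''-\psi_1^*g'$ is small. By gauge invariance and \eqref{lip}, the pair $g,g''$ satisfies (H2).

Proposition \ref{prop:local} gives maps $\Psi_i=\Exp\xi_i$ on $O_{p_i}$ with $\Psi_i^*g''-g$ small. Each $\xi_i$ vanishes outside $K$ and is small where $\rho\ge c+d/2$. Lemma \ref{lem:iso}, applied along the flow lines of $N$, shows that $\xi_i-\xi_k$ is small on $(B_i\cap B_k)\times[c-d,c+d]$.

Let $\chi_2$ be supported in $(c-d,c+d)$ and equal to $1$ on $[c-d/2,c+d/2]$. Define
\[
\xi:=\chi_2(\rho)\sum_if_i\,\xi_i,\qquad \psi_2:=\Exp\xi .
\]
The field $\xi$ is tame and supported in $K$, so $\psi_2$ is a diffeomorphism equal to the identity outside $K$. On $K\cap\{|\rho-c|\le d/2\}$, it differs locally from one of the $\xi_i$ by a small field. On $\{\rho\ge c+d/2\}$, it is small and $g''=g$. Hence $\psi_2^*g''-g$ is small on $K\cap\{\rho\ge c-d/2\}$, and so is $(\psi_1\circ\psi_2)^*g'-g$. This contradicts the definition of $c$. \qed

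\section{Proof of Theorem \ref{thm:full}}\label{sec:full}

Take $\rho=t+1-\min_Kt$. Then $\rho$ is pseudoconvex, $\rho\ge1$ on $K$, and $K_+=K$.

\step{The existence of clear rays}
Let $p\in K$. We first find a point $y\in\pa J^-(p)\setminus K$. The inextendible causal curve which avoids $K$ lies outside $J^-(p)$ for large $t$. If it meets $J^-(p)$, it crosses $\pa J^-(p)$, and we are done. Otherwise, consider a level set of $t$ lying below $K$. It is connected, and it meets both $J^-(p)$ and its complement. So it contains such a point $y$.

By global hyperbolicity, $y\in J^-(p)\setminus I^-(p)$, so $y$ is joined to $p$ by an achronal null geodesic $\gamma$. Choose $t_-$ slightly before the first time $\gamma$ meets $K$. Then $t_->t(y)$ and $\gamma(t_-)\in W$. By Proposition \ref{prop:ray}(b), $\gamma|_{[t_-,t_+]}$ is clear for $t_+$ slightly larger than $t(p)$. Its second endpoint lies in $\Omega\cap\{\rho>\rho(p)\}$. This proves (H1).

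\step{Raising the exponent}
Suppose the theorem fails for some exponent $\mu_0<1$ and some $m$. Taking $k=j$ and $\ep_0=1/j$, we get admissible $g_j,g_j'\to g_0$ in $C^\infty$ and $\ep_j\to0$, with $\D_W(g_j,g_j')\le\ep_j$, for which no diffeomorphism gives the stated bound.

Let $S$ be the set of $\mu\in[0,1]$ for which there are diffeomorphisms $\psi_j$, equal to the identity outside $K$ and converging to the identity in $C^\infty$, such that
\[
\|\psi_j^*g_j'-g_j\|_{C^q}=O(\ep_j^{\mu-\delta})\qquad\text{for all }q\text{ and all }\delta>0 .
\]
Clearly $0\in S$. We claim that $\mu:=\sup S$ belongs to $S$. Take $\mu_i\in S$ converging to $\mu$, with diffeomorphisms $\psi_{i,j}$. Choose $j_1<j_2<\cdots$ so that, for $j\ge j_i$,
\[
\|\psi_{i,j}-\id\|_{C^i}\le1/i,\qquad \|\psi_{i,j}^*g_j'-g_j\|_{C^i}\le\ep_j^{\mu_i-1/i}.
\]
Setting $\psi_j=\psi_{i,j}$ for $j_i\le j<j_{i+1}$ proves the claim.

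Suppose $\mu<1$, and use this $\mu$ to define tame and small. The pair $g_j,\psi_j^*g_j'$ satisfies (H2), because its data differ by at most $\ep_j$. Proposition \ref{prop:layer}, with $c=1$, gives a further tame diffeomorphism after which the difference of the metrics is small on all of $K$. By the last statement in (F1), $\mu+\delta\in S$ for some $\delta>0$. This contradicts the definition of $\mu$.

Hence $1\in S$. But then $\|\psi_j^*g_j'-g_j\|_{C^m}\le\ep_j^{\mu_0}$ for large $j$, contrary to the choice of the sequences. \qed

\section{Proof of Theorem \ref{thm:lateral}}\label{sec:lateral}

Let $p\in K_+$. The level set of $\rho$ through $p$ is timelike and has dimension $n\ge2$, so there is a null geodesic $\gamma$ tangent to it at $p$. By pseudoconvexity, $\rho\circ\gamma$ has a strict local minimum at $p$. Short null geodesic segments in a globally hyperbolic manifold are achronal. So, by Proposition \ref{prop:ray}(b), a short segment of $\gamma$ around $p$ is a clear ray with endpoints in $\Omega\cap\{\rho>\rho(p)\}$. This proves (H1).

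Suppose the theorem fails for some $c$ and $m$. Taking $\mu=\ep_0=1/j$ and $k=j$, we get admissible $g_j,g_j'\to g_0$ in $C^\infty$ and $\ep_j\to0$, with $\D_W(g_j,g_j')\le\ep_j$, for which no diffeomorphism gives the bound $\ep_j^{1/j}$.

Define tame and small using the exponent $0$. A sequence is then tame exactly when it tends to zero, so (H2) holds. Proposition \ref{prop:layer} gives $\psi_j$ and $\delta>0$ with
\[
\|\psi_j^*g_j'-g_j\|_{C^m(K\cap\{\rho\ge c\})}=O(\ep_j^\delta).
\]
For large $j$ the left side is at most $\ep_j^{\delta/2}\le\ep_j^{1/j}$, a contradiction. \qed

\appendix
\section{Appendix}

\subsection{Proof of Proposition \ref{prop:ray}}

If (a) fails, there is a sequence of curves, causal for admissible metrics converging to $g_0$, which leave $\T$ and whose endpoints converge to points of $\gamma$. All the metrics equal $g_0$ outside $K$, so global hyperbolicity confines the curves to a compact set. They are uniformly Lipschitz in $t$, so a subsequence converges to a causal curve of $g_0$ with endpoints on $\gamma$. By (i), the limit lies in $\gamma$. This is a contradiction.

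For (b) we use two facts from \cite[Chapter 10]{ON}. A causal curve can be deformed to a timelike curve, with the same endpoints, if it is not a null pregeodesic. The same is true of a null geodesic with an interior point conjugate to one of its endpoints.

Let $\gamma$ be the geodesic in (b). Any other causal curve from $\gamma(t_-)$ to $\gamma(t_0)$, preceded by $\gamma|_{[t',t_-]}$, would contradict achronality, by the first fact. So $\gamma|_{[t_-,t_0]}$ satisfies (i). Fix $t''\in(t',t_-)$. By the second fact, no point of $\gamma((t'',t_0])$ is conjugate to $\gamma(t'')$.

Let $y(s)$ be a timelike curve with $y(0)=\gamma(t'')$. For small $s$ and for $x$ near $\gamma([t_-,t_0])$, the branch $v(s,x)=\exp_{y(s)}^{-1}x$ along $\gamma$ is smooth. On $\gamma$,
\[
\pa_s\,g_0(v,v)=-2g_0(\dot y,v)\neq0 .
\]
So the equation $g_0(v,v)=0$ defines a smooth function $s=\hat\alpha(x)$. Its level sets are pieces of light cones, and it satisfies (ii) near $\gamma([t_-,t_0])$.

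If $t_+$ is close to $t_0$, then by (a) every causal curve from $\gamma(t_-)$ to $\gamma(t_+)$ stays in the domain of $\hat\alpha$. Along such a curve $\hat\alpha$ is monotone, and it has the same value at both ends. So the curve is tangent to $\nabla\hat\alpha$ and coincides with $\gamma$. This proves (i) on $[t_-,t_+]$. \qed

\subsection{Proof of Proposition \ref{prop:carl}}

We recall the standard proof of \eqref{carl} to show the uniformity. By compactness, $\nabla^2\rt+\lambda_0\,d\rt\otimes d\rt$ is positive on non-zero null vectors for some $\lambda_0$. By Finsler's lemma, a quadratic form which is positive on the null cone becomes positive definite after subtracting a suitable multiple of the metric. A partition of unity therefore gives a smooth $f$ such that $\nabla^2\rt+\lambda_0\,d\rt\otimes d\rt-fg$ is positive definite on $L$. Put $\theta=\lambda\vphi f$. For large $\lambda$, the form $\nabla^2\vphi-\theta g$ is positive definite, and
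\[
(\nabla^2\vphi+\theta g)(\nabla\vphi,\nabla\vphi)=\lambda^3\vphi^3\big(\lambda\,g^{-1}(d\rt,d\rt)^2+O(1)\big)>0 .
\]
Both inequalities persist under small changes of $g$ and $\rt$.

With $v=e^{\sigma\vphi}z$ we have $e^{\sigma\vphi}\Box_gz=S_1v+S_2v+O(\sigma|v|)$, where
\[
S_1v=\Box_gv+\sigma^2g^{-1}(d\vphi,d\vphi)v,\qquad S_2v=-2\sigma g^{-1}(d\vphi,dv)-\sigma(\Box_g\vphi-2\theta)v .
\]
Integration by parts gives
\[
\int S_1v\,S_2v=2\sigma\int(\nabla^2\vphi-\theta g)(\nabla v,\nabla v)+2\sigma^3\int(\nabla^2\vphi+\theta g)(\nabla\vphi,\nabla\vphi)\,v^2+O(\sigma)\int v^2 .
\]
Since $\|S_1v+S_2v\|^2\ge2\int S_1v\,S_2v$, this proves \eqref{carl} for large $\sigma$.

For \eqref{trace}, put $z_1=g^{-1}(d\alpha,dz)$ and consider the vector field
\[
Q=e^{2\sigma\vphi}\big(2z_1\nabla z-g^{-1}(dz,dz)\nabla\alpha+z^2N\big),
\]
where $N$ is a smooth vector field with $N\alpha=1$. In the divergence of $Q$ the Hessian terms of $z$ cancel, except for $2z_1\Box_gz$. Hence
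\[
|\operatorname{div}Q|\le Ce^{2\sigma\vphi}\big(|\Box_gz|^2+\sigma|dz|^2+\sigma|z|^2\big).
\]
By the eikonal equation, $Q\alpha=e^{2\sigma\vphi}(2z_1^2+z^2)$. The divergence theorem on $\{\alpha>s\}$ and \eqref{carl} now give \eqref{trace}, because $|Tz|\le C(|z_1|+|z|)$. \qed

\subsection{Proof of Proposition \ref{prop:cont}}

Put $E^\pm=G^\pm_{g'}-G^\pm_g$. Let $f$ range over the functions supported in a fixed compact subset of $Z_c$ with $\|f\|_{C^l}\le1$, where $l$ is large. Then $z=E^\pm f$ is tame in $C^2$ on compact sets, by (F3). Also $\Box_gz=(\Box_g-\Box_{g'})G^\pm_{g'}f$ is supported in $X_c$.

{\em Claim: if $z$ is weakly small in $W$, then $z$ is small in $C^1$ in $Z_c$.}

By (F1), $z$ is small in $C^1$ in $W$. Take $\chi_1\in C_c^\infty(\Omega)$ equal to $1$ near $K_+$, with $\rho$ pseudoconvex on its support. Given $c<c_1<c_2$, let $\chi_2(\rho)$ vanish near $\{\rho\le c\}$ and equal $1$ for $\rho\ge c_1$. Then $\Box_g(\chi_1\chi_2z)=[\Box_g,\chi_1\chi_2]z$. The terms containing a derivative of $\chi_1$ are supported in a compact subset of $W$, so they are small. The other terms are tame and supported in $\{\rho\le c_1\}$. By \eqref{carl}, with $\vphi=e^{\lambda\rho}$,
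\[
\|z\|_{L^2(\{\chi_1=1,\ \rho\ge c_2\})}\le e^{C\sigma}\cdot\text{small}+e^{-\sigma(e^{\lambda c_2}-e^{\lambda c_1})}\cdot\text{tame}.
\]
As $c_2>c$ is arbitrary, the claim follows from (F2) and (F1).

The volume forms of $g$ and $g'$ agree on $Z_c$. So, for $f_1,f_2$ supported in $Z_c$,
\begin{equation}\label{recip}
\langle E^+f_1,f_2\rangle=\langle f_1,E^-f_2\rangle .
\end{equation}
For $f$ supported in a compact subset of $W$, (H2) and \eqref{recip} show that $E^\pm f$ is weakly small in $W$. By the claim, it is small in $C^1$ in $Z_c$. By \eqref{recip} again, $E^\pm f$ is weakly small in $W$ for $f$ supported in a compact subset of $Z_c$. A second use of the claim completes the proof. \qed

\subsection{Almost isometries}

\begin{lemma}\label{lem:iso}
Let $\Psi_1,\Psi_2$ be tame maps such that $\Psi_1^*g'-g$ and $\Psi_2^*g'-g$ are small on a region swept out by a compact family of smooth curves. If $\Psi_1-\Psi_2$ and its first derivatives are small at the initial points of the curves, then $\Psi_1-\Psi_2$ is small on the region.
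\end{lemma}

\begin{proof}
In coordinates, the transformation law for the Christoffel symbols shows that $\Psi=\Psi_1$ and $\Psi=\Psi_2$ both satisfy
\[
\pa_i\pa_k\Psi^a=\Gamma(g)^l_{ik}\,\pa_l\Psi^a-\big(\Gamma(g')^a_{bc}\circ\Psi\big)\,\pa_i\Psi^b\,\pa_k\Psi^c+\text{small}.
\]
Along each curve this is a system of ordinary differential equations for $(\Psi,d\Psi)$, with a bounded Lipschitz constant. Gronwall's inequality shows that $\Psi_1-\Psi_2$ is small in $C^1$. Differentiating the equation gives the same for the higher derivatives.
\end{proof}

\end{document}
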